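# Barcodes of normals: a counterexample to the concurrent normals conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The concurrent normals conjecture asserts that every convex body in $\mathbb R^n$ has an interior point lying on normals from $2n$ boundary points. We disprove it. For every $d$ and all sufficiently large $n$, we construct a convex body with real-analytic, positively curved boundary such that no point of $\mathbb R^n$ lies on more than $2n-d$ normals. We regard the normals through a point as equilibria of a gradient flow parameterized by that point, and single out $n$ loci at which the generators of their Conley indices pass between equilibria, much as generators do in the Conley–Morse persistence barcode. We show that these loci need not have a common point, and amplify the defect by adding dimensions along two of them. The same viewpoint gives an interior point on eight normals for generic smooth bodies in every dimension $n\ge4$.

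## 1. Introduction

A *normal* of a convex body $K\subset\mathbb R^n$ at a boundary point $x$ is a line through $x$ perpendicular to a supporting hyperplane at $x$. We count normals by their feet $x$. Thus the center of an ellipsoid with distinct axes lies on $2n$ normals. The *concurrent normals conjecture* states that every convex body in $\mathbb R^n$ has an interior point lying on at least $2n$ normals [6, Problem A3].

For centrally symmetric bodies this follows from Lusternik–Schnirelmann theory. Heil [11, 12] proved the conjecture for $n\le3$ and obtained six normals for every $n\ge3$. Pardon [15] proved it for $n=4$ when the boundary is $C^{1,1}$. To our knowledge, the conjecture has remained open for every $n\ge5$, with six as the best general lower bound.

The normals through a point $q$ are the equilibria of a gradient flow on the sphere, so the problem concerns the bifurcations of a parameterized dynamical system. Dey, Lipiński and Soriano-Trigueros [7] describe bifurcations by following the generators of Conley indices. Their basic tool is the *attractor–repeller split* (AR-split), in which each generator of a piece is either inherited from the whole or coupled with a generator of adjacent degree in the other piece. The generators line up into strings, and a string can pass from one invariant set to another. Their theorems concern combinatorial systems. We borrow this language to describe the pairing of critical points, and prove directly what we need for smooth flows.

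For normals, a similar passage occurs at $n$ *hand-over loci*, where two equilibria exchange their roles. For an ellipsoid they all pass through the center. We move the generators of an intermediate Morse set to other equilibria, so that the loci no longer have a common point. We then add many dimensions in such a way that the many new equilibria coexist only near the two extreme loci. The outcome is our main result.

> For every $d$ and all sufficiently large $n$, there is a convex body in $\mathbb R^n$ with real-analytic, positively curved boundary such that every point of $\mathbb R^n$ lies on at most $2n-d$ normals (Theorem 6.1).

The hand-over loci dictate the construction, while the final upper bound is verified by an algebraic count. The loci also give a lower bound: two of them must meet, and this yields eight normals for generic smooth bodies in all dimensions $n\ge4$ (Theorem 4.3).

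Several earlier works are close to ours. Heil's argument uses the center of the minimal spherical shell, which lies in both extreme loci. Martinez-Maure [13] gave a body in $\mathbb R^4$ for which that particular point lies on only six normals. Grebennikov and Panina [10] studied bifurcations along a single normal. Polytopes are treated in [14], and Baire-typical bodies, which have points on infinitely many normals, in [16]. The pairing of critical points and its changes in families appear in the work of Barannikov [2], in the proof of Arnold's four-cusp conjecture by Chekanov and Pushkar [4], and in vineyards [5].

Section 2 explains the construction informally, and Section 3 collects standard facts. Section 4 introduces the hand-over loci and proves the lower bound. Section 5 develops the operation that adds dimensions, and Section 6 assembles the counterexample. Section 7 lists open questions.

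## 2. Motivation and Main Ideas

For a function $\varphi$ on a subset of $\mathbb R^k$ we write
$$\varphi_q(x):=\varphi(x)-\langle q,x\rangle .$$
Our goal is a function $g$ on $S^{n-1}$ such that every $g_q$ has fewer than $2n$ critical points. This section provides intuition only.

### 2.1. The quadratic example

Let $g(u)=\frac12\sum a_iu_i^2$ with $a_1<\dots<a_n$. For small generic $q$, the function $g_q$ has two critical points of each index $j$, located near $\pm e_{j+1}$. For $0<j<n-1$, the lower one ends a bar of degree $j-1$ in the barcode of sublevel sets, and the upper one starts a bar of degree $j$.

The two points exchange roles when $q_{j+1}$ changes sign. Likewise, the global minimum changes hands on $\{q_1=0\}$ and the global maximum on $\{q_n=0\}$. Each exchange requires two critical points of the corresponding index. The number $2n$ appears because all $n$ exchanges happen at the same point.

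### 2.2. Moving generators to other equilibria

Consider the saddle $P(a,b)=\frac12(a^2-b^2)$ on the unit disc, and regard it as a function on $S^{m+1}\subset\mathbb R^2\times\mathbb R^m$. The saddle point becomes a Morse set $S^{m-1}$, which a small quadratic perturbation breaks into $2m$ equilibria. Its Conley index, however, has only two generators, in degrees $1$ and $m$.

Topology forces these two generators to exist, but does not determine which Morse set carries them. If we slide the saddle out of the disc along its level line, they pass to equilibria on the boundary circle, whose number does not depend on $m$. Large Morse sets still occur for some values of $q$. They no longer occur where the minimum and the maximum change hands simultaneously.

### 2.3. Amplification

We now have a function with few critical points on the intersection of the two extreme loci. We add $m'$ dimensions so that the count increases by at most $2m'$ near the locus of the maximum and is bounded independently of $m'$ elsewhere. For large $m'$, only that locus matters. Repeating this with the locus of the minimum makes the intersection of the two loci the only place that matters.

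## 3. Preliminaries

### 3.1. Normals as critical points

Let $h\in C^\infty(S^{n-1})$ satisfy $\nabla^2h+h\,\mathrm{Id}>0$. Then $h$ is the support function of a convex body with smooth, positively curved boundary, and $u\mapsto\nabla h(u)+h(u)u$ is the inverse of its Gauss map. The normal at this boundary point is $\nabla h(u)+\mathbb Ru$. It contains $q$ exactly when $u$ is a critical point of $h_q$. Taking $h=1+\varepsilon g$ gives the following.

**Lemma 3.1.** Let $g$ be real-analytic on $S^{n-1}$. For small $\varepsilon>0$, the function $1+\varepsilon g$ is the support function of a convex body with real-analytic, positively curved boundary. The feet of its normals through $\varepsilon q$ correspond bijectively to the critical points of $g_q$.

### 3.2. The extreme loci

Let $T^-(g)$ be the set of $q$ for which $g_q$ fails to have a unique and nondegenerate global minimum. Define $T^+(g)$ in the same way using the global maximum.

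Having a unique nondegenerate global minimum is a $C^2$-open condition. Moreover, for large $|q|$ the function $g_q$ has exactly two critical points, both nondegenerate, and this is uniform over $C^2$-bounded sets of functions $g$. Hence we have:

**Lemma 3.2.** If $g^\nu\to g$ in $C^2$ and $q^\nu\in T^\pm(g^\nu)$, then $(q^\nu)$ is bounded and its limit points lie in $T^\pm(g)$. In particular, $T^\pm(g)$ is compact.

### 3.3. Multiplicities

A *polynomial function* $g$ on $S^{k-1}$, $k\ge2$, is the restriction of a real polynomial $F$. We write $x\cdot x=\sum x_i^2$, also for complex $x$. The critical points of $g_q$ correspond to the real solutions $(x,\lambda)$ of
$$\nabla F(x)-\lambda x=q,\qquad x\cdot x=1. \tag{3.1}$$

The *multiplicity* of a solution is the dimension of the local algebra of the system over $\mathbb C$. It is finite exactly when the solution is isolated among complex solutions. Let $M(g,q)$ be the sum of the multiplicities of the **real** solutions. It bounds the number of critical points of $g_q$ from above. It does not depend on $F$, because adding $(x\cdot x-1)\tau(x)$ to $F$ only shifts $\lambda$ by $2\tau(x)$.

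We use two standard facts about $N$ equations in $N$ complex unknowns.

- **Conservation of number** [1, §5]. Suppose holomorphic maps $\Phi^\nu$ converge locally uniformly to $\Phi$, and $\Phi$ has an isolated zero of multiplicity $e$. Then, for large $\nu$, the zeros of $\Phi^\nu$ in a fixed small ball around it have total multiplicity $e$.
- **Bézout's inequality** [9, §12.3]. The total multiplicity of the isolated solutions of a polynomial system is at most the product of the degrees.

By compactness of the sphere, real solutions of systems close to (3.1) are close to real solutions of (3.1). Conservation of number therefore gives:

**Lemma 3.3.** Suppose polynomials $F^\nu$ of bounded degree converge to $F$, and $q^\nu\to q$. Then their restrictions to the sphere satisfy $M(g^\nu,q^\nu)\le M(g,q)$ for large $\nu$.

## 4. Hand-over Loci

### 4.1. AR-splits and bars

Homology is taken over $\mathbb Z_2$. Let $u$ be a nondegenerate critical point of $\varphi\in C^\infty(S^{n-1})$, with index $j$ and value $t$. Its Conley index for the negative gradient flow has one generator, in degree $j$.

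Attaching the descending disc of $u$ to $\{\varphi<t\}$ gives the exact sequence of an AR-split with repeller $u$; compare [7, §5.2]. The connecting homomorphism sends the generator to the class of the descending sphere in $H_{j-1}(\{\varphi<t\})$. We call $u$ *coupled* if this class is nonzero, and *inherited* otherwise.

Call $\varphi$ *excellent* if it is a Morse function with distinct critical values. The homology of its sublevel sets then decomposes into strings, or bars [2]. An inherited point of index $j$ starts a bar of degree $j$, and a coupled one ends a bar of degree $j-1$. Only the bars started by the global minimum and the global maximum are infinite. Thus
$$\#\{\text{critical points}\}=2+2\,\#\{\text{finite bars}\}. \tag{4.1}$$

For arbitrary $\varphi$ and $0\le i\le n-2$, we say that $\varphi$ *has a bar of degree $i$* if
$$\widetilde H_i(\{\varphi<s\})\to\widetilde H_i(\{\varphi<s'\})$$
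is nonzero for some $s<s'$. This property persists under uniformly small perturbations. For excellent $\varphi$ it means that there is a finite bar of degree $i$.

### 4.2. The loci

Fix $g\in C^\infty(S^{n-1})$. On the cylinder $Z:=S^{n-1}\times\mathbb R$ define
$$E(u,t):=\nabla g(u)+(g(u)-t)u .$$
This is the unique $q$ for which $u$ is a critical point of $g_q$ with value $t$. We identify $(u,t)$ with this critical point. Its Hessian is $\nabla^2g(u)+(g(u)-t)\mathrm{Id}$, so nondegenerate points are dense in $Z$. The index is $0$ for $t\ll0$ and $n-1$ for $t\gg0$.

For almost every $q$ the function $g_q$ is excellent. Indeed, it is Morse at the regular values of $E$, and the difference of the critical values at $u\ne u'$ has gradient $u'-u\neq0$ with respect to $q$.

**Definition 4.1 (Hand-over locus).** Let $1\le j\le n-2$. A nondegenerate point of $Z$ is *early* if its index is less than $j$, or if it is coupled of index $j$. All other nondegenerate points are *late*. Let $X_j$ be the intersection of the closures of the early and the late points. The *$j$-th hand-over locus* is $T_j:=E(X_j)$. We also put $T_0:=T^-(g)$ and $T_{n-1}:=T^+(g)$.

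The set $X_j$ is compact. A degenerate critical point is a *fold* if its Hessian has a one-dimensional kernel on which the cubic term is nonzero. Let $\Sigma\subset Z$ be the set of degenerate points that are not folds.

**Lemma 4.2.** If $(u,t)\in X_j\setminus\Sigma$, then $\varphi:=g_{E(u,t)}$ has bars of degrees $j-1$ and $j$.

*Proof.* We first exclude folds. Near a fold, the functions of the family take the form
$$c+y^3-ay-|w_-|^2+|w_+|^2,\qquad w_-\in\mathbb R^i,$$
with $a$ small [1]. For $a>0$ there is a lower critical point of index $i$ and an upper one of index $i+1$.

The lower point is inherited. Its descending sphere, taken of fixed radius in $w_-$, can be translated to a fixed negative value of $y$ and contracted there, all below the critical level.

The upper point is coupled. Below its level, the ascending disc of the lower point is a closed submanifold of the open sublevel set. This disc meets the descending sphere of the upper point transversally in one point.

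Consequently, all nearby nondegenerate points are early if $i<j$, and all are late if $i\ge j$. So a fold does not belong to $X_j$.

Hence $u$ is nondegenerate. Its index is $j$, because the index is locally constant. By the Morse lemma with parameters, there is $\varepsilon>0$ such that every nearby point $(u',t')$, with function $\varphi'$, has descending and ascending discs reaching the levels $t'\mp3\varepsilon$. These discs depend continuously on $(u',t')$.

Suppose the descending sphere of $u$ bounded a chain in $\{\varphi<t\}$. This compact chain would also lie in $\{\varphi'<t'\}$, so all nearby points would be late. That is impossible, and therefore $\varphi$ has a bar of degree $j-1$.

Next, choose a late point $(u',t')$ so close that $\|\varphi'-\varphi\|_\infty+|t'-t|<\varepsilon$. It is inherited. Thus its descending disc and a chain in $\{\varphi'<t'\}$ form a $j$-cycle in $\{\varphi<t+\varepsilon\}$. This cycle meets the open ascending disc of $u'$ transversally in one point. That disc is a closed submanifold of $\{\varphi'<t'+3\varepsilon\}$, which contains $\{\varphi<t+2\varepsilon\}$. So the cycle is nonzero in the latter set, and $\varphi$ has a bar of degree $j$. ∎

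### 4.3. Eight normals

**Theorem 4.3.** Let $n\ge4$. Among convex bodies in $\mathbb R^n$ with smooth, positively curved boundary, there is a $C^\infty$-open dense set of bodies having an interior point on at least eight normals.

*Proof.* Let $g$ be the support function of the body $K$. Having an interior point $q$ with eight nondegenerate critical points is an open condition. It therefore suffices to treat functions $g$ with the following properties.

1. The set $\Sigma$ lies in a countable union of submanifolds of dimension at most $n-2$.
2. No $g_q$ has a local minimum of nullity at least $n-2$.
3. Every $g_q$ has finitely many global minimum points.

These properties are generic by jet and multijet transversality. Indeed, $Z$ has dimension $n$. Nullity $c$ imposes $\binom{c+1}2$ conditions, and vanishing of the cubic term on the kernel imposes $\binom{c+2}3$ more. This gives (1). It also gives (2), since the cubic term vanishes on the kernel at a local minimum, and the two numbers sum to more than $n$ when $c\ge n-2\ge2$. Finally, $r$ critical points with a common value impose $rn$ conditions on $r(n-1)+n+1$ unknowns. Hence $r\le n+1$, which gives (3).

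Put $j=n-2$. For $\beta>4$ define
$$V_\beta(q):=\frac{\int u\,e^{-\beta g_q(u)}\,du}{\int e^{-\beta g_q(u)}\,du}.$$
The derivative of $V_\beta$ is $\beta$ times a positive definite covariance matrix, and $V_\beta(q)-q/|q|\to0$ as $|q|\to\infty$. Thus $V_\beta$ is a diffeomorphism from $\mathbb R^n$ onto the open unit ball. Consider
$$\Psi:Z\times[0,\infty)\to\mathbb R^n,\qquad \Psi(u,t,s):=V_\beta(E(u,t))-su .$$

By Sard's theorem and (1), we can choose $v$ with $|v|<1/\beta$ such that:

- $v$ is a regular value of $\Psi$ and of its restriction to $\{s=0\}$;
- $v\notin\Psi(\Sigma\times[0,\infty))$;
- $g_{q_0}$ is excellent, where $q_0:=V_\beta^{-1}(v)$.

Then $\Gamma:=\Psi^{-1}(v)$ is a one-dimensional manifold whose boundary consists of the critical points of $g_{q_0}$. On $\Gamma$ we have $s\le2$. Also $t$ is bounded above on $\Gamma$, because $V_\beta(E(u,t))\to-u$ uniformly as $t\to\infty$.

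Suppose that $\Gamma$ has no point over $X_j$. Then the part of $\Gamma$ over the closure of the late points is open and closed in $\Gamma$. It is compact, since $t$ is bounded below on late points. Its boundary consists of the late critical points of $g_{q_0}$. These are the global maximum and both ends of every finite bar of degree at least $j$. Their number is odd, which is impossible for the boundary of a compact one-dimensional manifold.

We thus obtain $(u_\beta,t_\beta)\in X_j\setminus\Sigma$ and $s_\beta\in[0,2]$ with
$$|V_\beta(q_\beta)-s_\beta u_\beta|<1/\beta,\qquad q_\beta:=E(u_\beta,t_\beta).$$
Let $\beta\to\infty$ along a sequence for which these data converge to $u_*,t_*,s_*,q_*$. The probability measures defining $V_\beta(q_\beta)$ concentrate on the global minimum points of $g_{q_*}$. Hence $s_*u_*$ lies in the convex hull of those points.

If there were only one such point, it would equal $u_*$. But $(u_*,t_*)$ is a limit of late points, so its Hessian has at least $n-2$ nonpositive eigenvalues. This contradicts (2). Therefore $g_{q_*}$ has at least two global minimum points, and by (3) it has a bar of degree $0$.

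The point $q_*$ is interior to $K$. To see this, let $u\ne u'$ be minimum points with value $c$. Sublinearity of the support function of $K-q_*$ gives $c|u+u'|\le2c$, so $c\ge0$. If $c=0$, then $q_*$ is a boundary point with two outer normals, contrary to smoothness. So $c>0$.

For large $\beta$, the point $q_\beta$ is therefore interior and $g_{q_\beta}$ has a bar of degree $0$. By Lemma 4.2 it also has bars of degrees $n-3$ and $n-2$. These three degrees are distinct. For a nearby $q$ with $g_q$ excellent, (4.1) gives at least eight critical points. ∎

## 5. Inflation

### 5.1. Adding dimensions

We write $B$ for the closed unit ball of $\mathbb R^k$ and $S$ for its boundary, where $k\ge2$.

**Definition 5.1 (Inflation).** For a smooth function $F$ on $B$ and $\mu\in\mathbb R^m$, $m\ge1$, the *inflation* of $F$ is the function
$$F^\mu(x,z):=F(x)+\tfrac12\sum_{i=1}^m\mu_iz_i^2,\qquad (x,z)\in S^{k+m-1}\subset\mathbb R^k\times\mathbb R^m .$$
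We call $\mu$ *separated* if its entries are distinct. Parameters in $\mathbb R^k\times\mathbb R^m$ are written $(q,p)$.

**Definition 5.2 (Regular polynomial).** A polynomial on $\mathbb R^k$ is *regular* if it has the form $F=F_0+\varepsilon\sum x_i^D$, where $\varepsilon\ne0$, $\deg F_0<D$, and $D-2$ is a prime greater than $k$. We then put $C(F):=4(D-1)^k$.

Every polynomial is a limit of regular polynomials of one fixed degree. The next proposition says that an inflation has many critical points only near $\nabla F(B)\times\{0\}$. Note that $C(F)$ does not depend on $m$.

**Proposition 5.3 (The inflation count).** Let $F$ be regular, let $g=F|_S$, and fix $m$. Suppose $(q^\nu,p^\nu)\to(q,p)$ and $\mu^\nu\to0$, with every $\mu^\nu$ separated. Put $M_\nu:=M(F^{\mu^\nu},(q^\nu,p^\nu))$. Then the following hold for large $\nu$.

- **(a)** If $p\ne0$ or $q\notin\nabla F(B)$, then $M_\nu\le C(F)$.
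- **(b)** If $p=0$, $q\in\nabla F(B)$, and the Hessian of $F$ is definite on $B$, then $M_\nu\le M(g,q)+2m$.

The relevant Lagrange system is
$$\nabla F(x)-\lambda x=q,\qquad(\mu_i-\lambda)z_i=p_i,\qquad x\cdot x+z\cdot z=1. \tag{5.1}$$

**Example 5.4.** Let $p=0$, and let $x_0$ be a nondegenerate critical point of $F_q$ in the interior of $B$. For small separated $\mu$, each value $\lambda=\mu_i$ gives two solutions of (5.1), with $x$ near $x_0$ and $z$ on the $i$-th axis. These are the $m$ tied pairs of Section 2.1. So the term $2m$ in (b) is needed. ◊

We first record the finiteness property for which regularity was introduced.

**Lemma 5.5.** Let $F$ be regular, $q\in\mathbb R^k$ and $\rho\ge0$. The system
$$\nabla F(x)-\lambda x=q,\qquad\lambda^2(x\cdot x-1)+\rho=0 \tag{5.2}$$
has finitely many complex solutions, of total multiplicity at most $C(F)$. In particular, (3.1) has finitely many complex solutions.

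*Proof.* For fixed $\lambda$, the first $k$ equations have leading forms $\varepsilon Dx_i^{D-1}$, so they have finitely many solutions. Suppose (5.2) has infinitely many. Then $\lambda$ takes infinitely many values on the solution set. These values form a constructible subset of $\mathbb C$, so there is a sequence of solutions with $\lambda\to\infty$.

Along this sequence $x\cdot x\to1$, so the Hermitian norm $|x|$ stays away from zero. The equation $\lambda x=\nabla F(x)-q$ then forces $|x|\to\infty$. Pass to a subsequence with $x/|x|\to\xi$. Then $\xi\ne0$ and $\xi\cdot\xi=0$. Dividing the first $k$ equations by $|x|^{D-1}$ and passing to the limit gives
$$\varepsilon D\,\xi_i^{D-1}=\kappa\,\xi_i\qquad(i=1,\dots,k)$$
for some $\kappa\in\mathbb C$.

Thus all nonzero $\xi_i$ have the same $\ell$-th power, where $\ell=D-2$. It follows that $\xi\cdot\xi$ is a nonzero multiple of a nonempty sum of at most $k$ many $\ell$-th roots of unity. Such a sum cannot vanish, because $k<\ell$ and the minimal polynomial of a primitive $\ell$-th root is $1+X+\dots+X^{\ell-1}$. This is a contradiction.

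The bound follows from Bézout's inequality. Finally, solutions of (3.1) solve (5.2) with $\rho=0$. ∎

*Proof of Proposition 5.3.* Consider the limit system, namely (5.1) with $\mu=0$. A real solution with $\lambda=0$ requires $p=0$ and $q\in\nabla F(B)$.

(a) Here every real solution of the limit system has $\lambda\ne0$. Near such a solution we can eliminate $z=-p/\lambda$. This gives (5.2) with $\rho=|p|^2$ and preserves multiplicities. Hence $M(F^0,(q,p))\le C(F)$, and Lemma 3.3 applies.

(b) Since the Hessian is definite, there is exactly one $x_0\in B$ with $\nabla F(x_0)=q$. The real solutions of the limit system are of two kinds.

- Those with $\lambda\neq0$ have $z=0$. They are the real solutions of (3.1) with $\lambda\ne0$, with the same multiplicities.
- Those with $\lambda=0$ have $x=x_0$.

By the holomorphic implicit function theorem, near $(x_0,0)$ and for $q'$ near $q$, the equation $\nabla F(x)-\lambda x=q'$ is equivalent to $x=y(\lambda,q')$ for a holomorphic map $y$. Put
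$$\psi(\lambda,q'):=1-y(\lambda,q')\cdot y(\lambda,q'),\qquad e:=\operatorname{ord}_{\lambda=0}\psi(\lambda,q).$$
If $|x_0|<1$, then $e=0$. If $|x_0|=1$, then $e$ is the multiplicity of the solution $(x_0,0)$ of (3.1), which is finite by Lemma 5.5. In both cases the solutions of the first kind have total multiplicity $M(g,q)-e$.

By conservation of number, the solutions of the $\nu$-th system near those of the first kind contribute at most $M(g,q)-e$. By compactness, for large $\nu$ all its other real solutions have $(x,\lambda)$ in a prescribed small neighborhood of $(x_0,0)$. Dropping the superscript on $\mu$ and $p$, they solve
$$(\mu_i-\lambda)z_i=p_i,\qquad z\cdot z=\psi(\lambda,q^\nu). \tag{5.3}$$

As in the classical treatment of quadratic functions on a sphere [8], we use a secular function:
$$\Theta_\nu(\lambda):=\prod_{i=1}^m(\mu_i-\lambda)^2\left(\psi(\lambda,q^\nu)-\sum_{i=1}^m\frac{p_i^2}{(\mu_i-\lambda)^2}\right).$$
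It is holomorphic on a fixed small disc around $0$. We claim that the solutions of (5.3) with $\lambda=\lambda_0$ have total multiplicity at most $\operatorname{ord}_{\lambda_0}\Theta_\nu$.

If $\lambda_0$ differs from every $\mu_i$, the claim follows by eliminating $z$. If $\lambda_0=\mu_i$, solutions exist only when $p_i=0$. Since $\mu$ is separated, we can then eliminate every $z_l$ with $l\ne i$. This leaves
$$(\mu_i-\lambda)z_i=0,\qquad z_i^2=\chi(\lambda):=\psi(\lambda,q^\nu)-\sum_{l\ne i}\frac{p_l^2}{(\mu_l-\lambda)^2}.$$
The line $\lambda=\mu_i$ meets the second curve with total multiplicity $2$. The line $z_i=0$ contributes $\operatorname{ord}_{\mu_i}\chi$ over $\lambda=\mu_i$. The sum equals $\operatorname{ord}_{\mu_i}\Theta_\nu$, which proves the claim.

Finally, $\Theta_\nu$ converges uniformly to $\lambda^{2m}\psi(\lambda,q)$. By Hurwitz's theorem it has $2m+e$ zeros near $0$ for large $\nu$. Therefore
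$$M_\nu\le(M(g,q)-e)+(2m+e)=M(g,q)+2m.\qquad∎$$

### 5.2. Inflating along an extreme locus

The set $\nabla F(B)$ depends on how $g$ is extended to the ball. We now show that it can be confined to any neighborhood of the locus where the minimum, or the maximum, changes hands.

**Proposition 5.6 (Localization).** Let $g$ be a polynomial function on $S$ and $U$ an open neighborhood of $T^-(g)$. There is a polynomial $F$ with $F|_S=g$, with positive definite Hessian on $B$, and with $\nabla F(B)\subset U$. The same holds for $T^+(g)$ with a negative definite Hessian.

We use the following special case of a theorem of Caffarelli, Nirenberg and Spruck [3, Theorem 1.1]. For $g\in C^\infty(S)$ and $c>0$, there is a strictly convex $F\in C^\infty(B)$, smooth up to the boundary, with $F|_S=g$ and $\det\nabla^2F=c^k$.

*Proof.* For $q\notin U$, let $u=u(q)$ be the minimum point of $g_q$. There is $\eta>0$, independent of $q\notin U$, such that
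$$g_q(v)-g_q(u)\ge\eta\,(1-\langle u,v\rangle)\qquad\text{for all }v\in S. \tag{5.4}$$
Indeed, $1-\langle u,v\rangle=\frac12|u-v|^2$, so such a bound holds uniformly on a $C^2$-neighborhood of any function with a unique nondegenerate minimum. Compactness handles bounded $q$. For large $|q|$, apply the same observation to $g_q/|q|$, which is close to the compact family of unit linear functions.

Put $c=\eta/4$ and take $F$ from the quoted theorem. Its Hessian is positive definite on $B$. Fix $q\notin U$ and set
$$w(x):=g_q(u)+\eta\,(1-\langle u,x\rangle)-c\,(1-|x|^2).$$
By (5.4), $F_q\ge w$ on $S$. At an interior minimum of $F_q-w$ we would have $\nabla^2F\ge2c\,\mathrm{Id}$, contradicting $\det\nabla^2F=c^k$. Hence $F_q\ge w$ on $B$. Since $1-|x|^2\le2(1-\langle u,x\rangle)$, we get
$$F_q(x)-F_q(u)\ge\tfrac\eta2\,(1-\langle u,x\rangle)\qquad\text{for all }x\in B .$$

Thus $u$ is the only minimum point of $F_q$ on $B$, and $\nabla F_q(u)\ne0$. Any critical point of the convex function $F_q$ would be a minimum point, so there is none. This proves $\nabla F(B)\subset U$.

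Let $\tilde g$ be a polynomial extending $g$. Then $F=\tilde g+(1-|x|^2)\tau$ with $\tau$ smooth on $B$. Replacing $\tau$ by a sufficiently $C^2$-close polynomial preserves the three required properties. For $T^+(g)$, apply the result to $-g$ and $-U$, and change the sign of $F$. ∎

## 6. The Counterexample

**Theorem 6.1.** For every integer $d\ge1$ there is $n_0$ with the following property. For every $n\ge n_0$ there is a polynomial function $g$ on $S^{n-1}$ such that
$$M(g,q)\le2n-d\qquad\text{for all }q\in\mathbb R^n .$$
Consequently, there are convex bodies in $\mathbb R^n$, arbitrarily close to the unit ball and with real-analytic, positively curved boundary, such that every point of $\mathbb R^n$ lies on at most $2n-d$ normals.

The second statement follows from the first by Lemma 3.1. We prove the first after constructing the two-dimensional function described in Section 2.2.

### 6.1. The displaced saddle

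**Definition 6.2 (Simple extremum).** A smooth function on $B$ has a *simple minimum* if it has a unique global minimum point, this point lies on $S$, it is nondegenerate for the restriction to $S$, and the full gradient there is nonzero. A *simple maximum* is defined analogously.

For every $m\ge1$ we have
$$(q,0)\notin T^-(F^0)\iff F_q\text{ has a simple minimum}, \tag{6.1}$$
and likewise for $T^+$ and maxima. Indeed, $F^0$ is pulled back along the projection $S^{k+m-1}\to B$, whose fibers are single points exactly over $S$. At a critical point $(u,0)$ with $\nabla F_q(u)=\lambda u$, the Hessian is the direct sum of the Hessian on $S$ and $-\lambda\,\mathrm{Id}_m$.

**Lemma 6.3.** There is a regular polynomial $f$ on $\mathbb R^2$ such that, for every $q\in\nabla f(B)$, the function $f_q$ has a simple minimum or a simple maximum.

*Proof.* By (6.1), Lemma 3.2 and compactness of $B$, the required property is $C^2$-open. It therefore suffices to find a smooth $f$. We construct one with $0\notin\nabla f(B)$ such that $f_q$ has a simple extremum for every $q\ne0$.

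Let $P(a,b)=\frac12(a^2-b^2)$ and $u_0=(1,1)/\sqrt2$. Let $I$ be the segment from $0$ to $u_0$, on which $P$ vanishes. The function $P_q$ is harmonic and nonconstant. So its extrema over $B$ are attained only on $S$, and with nonzero gradient by Hopf's lemma.

Write $q=(q_1,q_2)$. If $q_2\ne0$, the minimum is attained on the half circle $q_2b>0$. There
$$P_q=a^2-\tfrac12-q_1a-|q_2|\sqrt{1-a^2},$$
which has positive second derivative in $a$. Hence the minimum is simple. Symmetrically, the maximum is simple if $q_1\ne0$.

If both coordinates are nonzero, the two simple extrema are different points. If $q_1=0\ne q_2$, the minimum has $a=0$. If $q_2=0\neq q_1$, the maximum has $b=0$. In all cases:

> For every $q\neq0$, the function $P_q$ has a simple extremum outside $I$.

For $q=0$, neither extreme value is attained on $I$.

For small $w>0$, choose a diffeomorphism $\phi$ of $\mathbb R^2$, supported in the $w$-neighborhood of the segment from $0$ to $2u_0$, with $\phi(2u_0)=0$. Put $f=P\circ\phi$. Its only critical point is $2u_0\notin B$. On that neighborhood both $|P|$ and $|f|$ are at most $3w$. Within $B$, the functions $f$ and $P$ differ only at distance at most $w$ from $I$.

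Suppose an extreme value of $P_q$ is not attained on $I$. Then, for all sufficiently small $w$ and all $q'$ in a neighborhood of $q$, the corresponding extrema of $P_{q'}$ and $f_{q'}$ are attained at the same points, and the two functions agree near those points. At $q=0$ this applies to both extrema. By compactness, for all sufficiently small $w$ the function $f_q$ has a simple extremum whenever $0<|q|\le3$.

Now let $|q|\ge3$. Both extrema of $P_q$ are simple. The only new cases are $q_2=0$ for the minimum and $q_1=0$ for the maximum. If $q_2=0$, then $P_q=a^2-\frac12-q_1a$ on $S$ with $|q_1|>2$, so its minimum is unique and nondegenerate. The other case is symmetric.

Suppose $\langle q,u_0\rangle\le0$ and $w\le1/6$. Within distance $w$ of $I$, both $P_q$ and $f_q$ are at least
$$-3w-w|q|>\tfrac12-|q|\ge\min_BP_q .$$
So the simple minimum is unaffected. If $\langle q,u_0\rangle\ge0$, the same argument applies to the maximum. ∎

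### 6.2. Three inflations

We use one observation twice. Let $F$ be a polynomial with definite Hessian on $B$, and suppose that $M(F|_S,q)\le N$ for all $q$ in $\nabla F(B)$, or for all $q$ in $\nabla F(B)\cap T^-(F|_S)$. By Lemmas 3.2 and 3.3 and compactness of $B$, the same holds after adding $\varepsilon\sum x_i^D$ with $D$ fixed and $\varepsilon$ small. Hence we may assume that such an $F$ is regular.

*Proof of Theorem 6.1.*

**Step 1: few critical points where both extrema change hands.** Take $f$ from Lemma 6.3 and put $C_1:=C(f)$. Choose $m_1\ge1$ so that $k_1:=2+m_1$ satisfies
$$2k_1\ge C_1+d .$$
We claim that for a sufficiently small separated $\mu\in\mathbb R^{m_1}$, the function $g_1:=f^\mu$ on $S^{k_1-1}$ satisfies
$$M(g_1,\cdot)\le C_1\quad\text{on }T^-(g_1)\cap T^+(g_1). \tag{6.2}$$

Otherwise there are separated $\mu^\nu\to0$ and points violating (6.2). By Lemma 3.2, a subsequence of these points converges to some $(q,p)\in T^-(f^0)\cap T^+(f^0)$. By (6.1) and Lemma 6.3, either $p\ne0$ or $q\notin\nabla f(B)$. This contradicts Proposition 5.3(a).

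**Step 2: inflation along the locus of the maximum.** By Lemma 3.3, the set
$$A:=\{q\in T^-(g_1):M(g_1,q)>C_1\}$$
is closed. By (6.2), it is disjoint from $T^+(g_1)$. Apply Proposition 5.6 to $T^+(g_1)$, with $U$ the complement of $A$, and then use the observation above. We obtain a regular polynomial $F$ on $\mathbb R^{k_1}$, with negative definite Hessian on $B$, such that
$$M(F|_S,\cdot)\le C_1\quad\text{on }\nabla F(B)\cap T^-(F|_S). \tag{6.3}$$

Choose $m_2$ with $2m_2\ge C(F)$, and put $k_2:=k_1+m_2$. We claim that for a sufficiently small separated $\mu\in\mathbb R^{m_2}$, the function $g_2:=F^\mu$ on $S^{k_2-1}$ satisfies
$$M(g_2,\cdot)\le C_1+2m_2\quad\text{on }T^-(g_2). \tag{6.4}$$

Otherwise, as in Step 1, violating points converge to some $(q,p)\in T^-(F^0)$. If $p\ne0$ or $q\notin\nabla F(B)$, Proposition 5.3(a) gives the bound $C(F)\le2m_2$, a contradiction.

So $p=0$ and $q\in\nabla F(B)$. The strictly concave function $F_q$ attains its minimum only on $S$. Its gradient does not vanish there, because a critical point would be its strict maximum. By (6.1), the minimum is not simple. Hence the minimum of the restriction to $S$ is either not unique or degenerate, that is, $q\in T^-(F|_S)$. Now (6.3) and Proposition 5.3(b) give the bound $C_1+2m_2$, again a contradiction.

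**Step 3: inflation along the locus of the minimum.** By Lemma 3.3 and (6.4), the set
$$U:=\{q:M(g_2,q)\le C_1+2m_2\}$$
is an open neighborhood of $T^-(g_2)$. Proposition 5.6 and the observation above give a regular polynomial $G$ on $\mathbb R^{k_2}$, with positive definite Hessian on $B$, such that
$$M(G|_S,\cdot)\le C_1+2m_2\quad\text{on }\nabla G(B). \tag{6.5}$$

Put $n_0:=k_2+C(G)$. Given $n\ge n_0$, let $m_3:=n-k_2$. We claim that for a sufficiently small separated $\mu\in\mathbb R^{m_3}$, the function $g:=G^\mu$ on $S^{n-1}$ satisfies
$$M(g,\cdot)\le C_1+2m_2+2m_3\quad\text{on all of }\mathbb R^n. \tag{6.6}$$

Otherwise there are separated $\mu^\nu\to0$ and points violating (6.6). These points are bounded, since $M=2$ outside a fixed ball. Let $(q,p)$ be a limit point. If $p\ne0$ or $q\notin\nabla G(B)$, Proposition 5.3(a) gives the bound $C(G)\le m_3$. In the remaining case, (6.5) and Proposition 5.3(b) give the bound $C_1+2m_2+2m_3$. Both cases are contradictions.

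Finally, $n=k_1+m_2+m_3$, so
$$C_1+2m_2+2m_3=2n-(2k_1-C_1)\le2n-d.\qquad∎$$

**Remark 6.4.** Step 1 shows that the hand-over loci need not have a common point. If $q\in T_j$, then $g_q$ has a critical point of some index $i$ and nullity $c$ with $i\le j\le i+c$. Such a point has multiplicity at least $c+1$. Hence a point common to all the loci of $g_1$ would have $M\ge k_1$. By (6.2), there is no such point once $k_1>C_1$.

## 7. Discussion

The barcode explains both results. The pairing of critical points forces two hand-over loci to meet, which gives eight normals. It does not force all the loci to meet, because generators can pass between Morse sets of very different sizes. Several questions remain.

- **The smallest dimension.** We have not estimated $n_0$, and the polynomial approximations in the proof presumably make it very large. In particular, our results do not decide the conjecture for $n=5$.
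- **The true growth rate.** Let $N(n)$ be the largest number such that every convex body in $\mathbb R^n$ with smooth, positively curved boundary has an interior point on $N(n)$ normals. Theorem 6.1 shows that $2n-N(n)\to\infty$. Is $N(n)=o(n)$? Is $N(n)$ unbounded?
- **Removing genericity.** Theorem 4.3 concerns an open dense set of smooth bodies. Does every convex body in $\mathbb R^n$, $n\ge4$, have an interior point on eight normals?

## Appendix A. Notation and Symbols

| Notation | Description | Ref. |
|---|---|---|
| $\varphi_q$ | the function $\varphi-\langle q,\cdot\rangle$ | Sec. 2 |
| $T^-(g)$, $T^+(g)$ | parameters without a unique nondegenerate global minimum, respectively maximum | Sec. 3.2 |
| $M(g,q)$ | number of real critical points of $g_q$, with multiplicity | Sec. 3.3 |
| $Z$, $E$ | cylinder of critical points and its map to the parameter space | Sec. 4.2 |
| $X_j$, $T_j$ | frontier between early and late points, and the hand-over locus | Def. 4.1 |
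| $B$, $S$ | closed unit ball and its boundary | Sec. 5.1 |
| $F^\mu$ | inflation of $F$ | Def. 5.1 |
| $C(F)$ | Bézout bound of a regular polynomial | Def. 5.2 |
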